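# Teichmüller space is bounded in the pressure metric of the Hitchin component

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed surface of genus $g\ge2$ and every $d\ge3$, the mapping class group fixes a point in the pressure completion of the $\mathrm{PSL}_d(\mathbb R)$-Hitchin component. Hence the Fuchsian locus has finite diameter, which answers a question of Blayac, Hamenstädt, Marty and Monti. For $g\ge3$ the diameter is $O(\sqrt{\log g/g})$, uniformly in $d$.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge 2$, with Teichmüller space $\mathcal T$. For $d\ge3$, let $\mathrm{Hit}$ be the Hitchin component of representations $\pi_1S\to \mathrm{PSL}_d(\mathbb R)$. The irreducible representation $\tau:\mathrm{PSL}_2(\mathbb R)\to\mathrm{PSL}_d(\mathbb R)$ identifies $\mathcal T$ with the *Fuchsian locus* of $\mathrm{Hit}$.

Let $\mathfrak a=\{v\in\mathbb R^d:\sum v_i=0\}$, let $\mathfrak a^+$ be the closed cone of non-increasing vectors, and let $\lambda$ be the Jordan projection. Fix a linear form $\varphi$ that is positive on $\mathfrak a^+\setminus\{0\}$, and put $\ell_\rho(\eta)=\varphi(\lambda(\rho(\eta)))$. Let $R_T(\rho)$ be the set of primitive conjugacy classes with $\ell_\rho\le T$, and let $h(\rho)$ be its exponential growth rate. Following Bridgeman, Canary, Labourie and Sambarino [BCLS], set
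$$\mathbf J(\rho,\rho')=\frac{h(\rho')}{h(\rho)}\lim_{T\to\infty}\frac1{\#R_T(\rho)}\sum_{\eta\in R_T(\rho)}\frac{\ell_{\rho'}(\eta)}{\ell_\rho(\eta)},\qquad \|\dot\rho_t\|^2=\partial_s^2\big|_{s=0}\mathbf J(\rho_t,\rho_{t+s}).$$
Let $d_P$ be the resulting path pseudo-distance and $\overline{\mathrm{Hit}}$ its Hausdorff completion. The group $\mathrm{Mod}(S)$ acts by isometries.

On vectors tangent to $\mathcal T$ we have
$$\|v\|^2=\frac{C_0}{g-1}\|v\|_{WP}^2, \tag{1}$$
where $C_0$ is an absolute constant and $WP$ is the Weil–Petersson metric [W1; Mc, Theorem 1.12]. The Weil–Petersson completion $\overline{\mathcal T}$ is the space of marked noded surfaces [Ma]. So the inclusion extends to an equivariant Lipschitz map $\iota:\overline{\mathcal T}\to\overline{\mathrm{Hit}}$. The *parts* of a noded surface are the components of the complement of its nodes.

### Previous results

The best results I know of are due to Blayac, Hamenstädt, Marty and Monti [BHMM]. They assume that $g\ge3$ and that $\varphi$ comes from a "nice" Finsler metric. For a subsurface $S_0$ of genus at most $g-2$ with connected boundary, they prove that:

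- a copy of the Teichmüller space of $S_0$, with fixed boundary length, has finite $d_P$-diameter;
- the subgroup $\mathrm{Mod}(S_0)$ fixes a point of $\overline{\mathrm{Hit}}$.

For $g\ge5$ they also bound $d_P$ on $\mathcal T$ linearly by distance in a graph of separating curves. They ask in [BHMM, §8.1] whether the Fuchsian locus has finite diameter.

In other settings, $\mathrm{Out}(F_r)$ fixes a point in the entropy completion of outer space for $r\ge4$ [ACR], and quasi-Fuchsian space has finite pressure diameter [FHJZ].

### New results

**Theorem.** *Let $g\ge2$ and $d\ge3$, and let $\varphi$ be any linear form that is positive on $\mathfrak a^+\setminus\{0\}$.*

1. *The whole group $\mathrm{Mod}(S)$ fixes a point $p\in\overline{\mathrm{Hit}}$. In particular, all its orbits in $\mathrm{Hit}$ are bounded.*
2. *The whole Fuchsian locus has finite $d_P$-diameter.*
3. *If $g\ge3$, then $\iota$ sends every marked noded surface with at least three parts to the single point $p$.*
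4. *If $g\geq3$, then $\operatorname{diam}(\mathcal T,d_P)\le C\sqrt{(\log g)/g}$, where $C$ is independent of $g$, $d$ and $\varphi$.*

The theorem covers the metrics of [BHMM], the original spectral radius metric of [BCLS], and the Hilbert length metric. It does not cover the simple root metrics. It also leaves open whether all of $\mathrm{Hit}$ is bounded; by part 1, this is now equivalent to boundedness of $\mathrm{Hit}/\mathrm{Mod}(S)$.

Part 2 follows from part 1. Indeed, $X\mapsto d_P(X,p)$ is $\mathrm{Mod}(S)$-invariant and Weil–Petersson Lipschitz, and moduli space has finite Weil–Petersson diameter.

### Method and credit

From [BHMM] I take Lemma 1, the product formula (3), and three ideas:

- positivity controls derivatives of lengths;
- crossings of a strongly grafted curve are exponentially rare;
- after infinite grafting, a piece of smaller entropy can be deformed at no cost.

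The third idea also drives [ACR]. The versions needed here are proved below.

The main new estimate is Proposition 5(b): grafting to infinity along widely spaced curves has uniformly *small* cost. Its uniformity comes from a resolvent bound. It allows us to pass between different multicurves at zero limiting cost, so that arbitrarily many such moves can be chained. In genus two there is no room for the argument used in higher genus, and a cusp takes the role of the piece of large entropy.

We normalize $\varphi(\mathbf u)=1$, where $\mathbf u=\frac12(d-1,d-3,\dots,1-d)$. This does not change $d_P$, and it makes $\ell_X$ the hyperbolic length for $X\in\mathcal T$. Unless called absolute, constants may depend on $d$ and $\varphi$.

## 2. Two general estimates

Fix a reference hyperbolic metric and its geodesic flow on $T^1S$. For an analytic path $\rho_t$ in $\mathrm{Hit}$ there is a smooth family of positive Hölder functions $f_t$ with $\int_\eta f_t=\ell_{\rho_t}(\eta)$ [BCLS; BHMM, §2.2]. We use the following standard facts [PP].

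Extend entropy homogeneously to finite invariant measures. It is affine and upper semicontinuous. We have $\operatorname{ent}(m)\le h(\rho_t)\int f_t\,dm$, with equality exactly for the multiples of one measure $m_t$. Normalize it by $\int f_t\,dm_t=1$. For continuous $F$,
$$\int F\,dm_t=\lim_{T\to\infty}\frac1{\#R_T(\rho_t)}\sum_{\eta\in R_T(\rho_t)}\frac{\int_\eta F}{\ell_{\rho_t}(\eta)}. \tag{2}$$
For any function $N\geq0$ on conjugacy classes, write $\langle N\rangle_\rho$ for the upper limit of the averages of $N/\ell_\rho$ over $R_T(\rho)$.

**Lemma 1** ([BHMM, §7.1]). *Put $A(t)=\int\dot f_t\,dm_t$ and $B(t)=\int\ddot f_t\,dm_t$. Then*
$$\operatorname{length}(\rho|_{[t_0,t_1]})^2\le(t_1-t_0)\Big(A(t_0)-A(t_1)+\int_{t_0}^{t_1}B\Big).$$

*Proof.* The function $s\mapsto\mathbf J(\rho_t,\rho_{t+s})$ is minimal at $0$, so $h'/h=-A$. Hence
$$\|\dot\rho_t\|^2=h''/h+2Ah'/h+B=B-A'-A^2\le B-A'.$$
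Now apply Cauchy–Schwarz. ∎

**Lemma 2.** *Let $M_j=P_jD_j$, $1\le j\le k$, be $N\times N$ matrices, with $P_j,D_j$ smooth in $t$ and $D_j$ positive diagonal. Let $F$ be the logarithm of the spectral radius of $M_1\cdots M_k$. Suppose that, at a given $t$, all $P_j$ have entries in $[\theta',1/\theta']$, and all but $k'$ of them have entries in $[\theta,1/\theta]$. Then the following hold with $E=C(\theta,N)k+C(\theta',N)k'$.*

*(a) $|F-\sum_j\log\max D_j|\le E$.*

*(b) Put $\xi_j(I,J)=\log M_j(I,J)$ and $\pi_j(J)=D_j(J)/\max D_j$. If*
$$\pi_j(J)\big(|\dot\xi_j|+|\dot\xi_j|^2+|\ddot\xi_j|\big)(I,J)\le\kappa\quad\text{for all }j,I,J,$$
*then $|\dot F|+|\ddot F|\le\kappa E$.*

*Proof.* For (a), compare each $P_j$ entrywise with multiples of the all-ones matrix.

For (b), extend the sequence periodically and put
$$F_n=\log\sum_{I_0,\dots,I_{nk}}\ \prod_{j=1}^{nk}M_j(I_{j-1},I_j).$$
By Perron–Frobenius, $F_n/n\to F$ with two derivatives. The normalized summands are the law of a Markov chain $(I_j)$. Writing $\xi_j$ for $\xi_j(I_{j-1},I_j)$, we have
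$$\dot F_n=\mathbb E\sum\dot\xi_j,\qquad \ddot F_n=\mathbb E\sum\ddot\xi_j+\operatorname{Var}\sum\dot\xi_j.$$

Let $\theta_j=\theta'$ at the $nk'$ exceptional indices and $\theta_j=\theta$ elsewhere. Conditioning on all other states gives $\mathbb P(I_j=J)\le(\theta_j\theta_{j+1})^{-2}\pi_j(J)$. Therefore
$$\mathbb E\big(|\dot\xi_j|+|\dot\xi_j|^2+|\ddot\xi_j|\big)\le N\kappa(\theta_j\theta_{j+1})^{-2}.$$

The transition probabilities satisfy $p_j(I,J)\ge\theta_j^4p_j(I',J)$. So $p_j$ is $\theta_j^4$ times the law of $I_j$, plus $1-\theta_j^4$ times a Markov kernel carrying the law of $I_{j-1}$ to that of $I_j$. It thus contracts mean-zero functions in $L^2$ by the factor $1-\theta_j^4$. For $j\le i$ we get
$$|\operatorname{Cov}(\dot\xi_j,\dot\xi_i)|\le\|\dot\xi_j\|_2\|\dot\xi_i\|_2\prod_{j<r<i}(1-\theta_r^4).$$
Pairs for which $[j,i+1]$ contains no exceptional index contribute at most $C(\theta,N)\kappa nk$. There are $O((r+2)nk')$ other pairs with $i-j=r$, and together they contribute at most $C(\theta',N)\kappa nk'$. Divide by $n$. ∎

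## 3. Grafting to infinity

### Pieces

Orient every simple closed curve once and for all. Let $X\in\mathcal T$ and let $\mathcal D$ be a geodesic multicurve. Its *pieces* are the bordered surfaces obtained by cutting along it. An *orthogeodesic* is a nontrivial oriented geodesic arc in a piece, perpendicular to the boundary at both ends.

For a piece $Y$, let $\delta(Y)$ be its critical exponent and let $\hat Y$ be $Y$ with funnels attached. Put $\delta_{\mathcal D}(X)=\max_Y\delta(Y)$, and call $Y$ *dominant* if it attains this maximum. By the Elstrodt–Patterson–Sullivan theorem [Su], the bottom $\lambda_0(\hat Y)$ of the Laplace spectrum is $\delta(Y)(1-\delta(Y))$ if $\delta(Y)\ge\frac12$, and is $\frac14$ otherwise.

### The product formula

Choose the basis so that $\tau(\operatorname{diag}(e^{x/2},e^{-x/2}))=\exp(x\mathbf u)$. Fix $z\in\mathfrak a\setminus\mathbb R\mathbf u$, for example $z=(1,-2,1,0,\dots,0)$. This is where we need $d\ge3$.

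*Grafting* $X$ along a curve with *height* $H\ge0$ means bending along that curve by $\exp(Hz)$, in a frame adapted to its oriented axis. Grafting along the components of $\mathcal D$ gives a representation $\rho\in\mathrm{Hit}$. Curves inside the pieces keep their lengths, so $h(\rho)\ge\delta_{\mathcal D}(X)$.

Suppose that a closed geodesic $\eta$ crosses $\mathcal D$ exactly $k=k(\eta)\ge1$ times. Join consecutive lifts of $\mathcal D$ crossed by its axis by their common perpendiculars. This gives a cyclic sequence of orthogeodesics $o_1,\dots,o_k$, of lengths $l_j$. Let $x_j$ be the signed distance, along the $j$-th lift, from the end of $o_j$ to the start of $o_{j+1}$. The data $(o_j,x_j)$ determine $\eta$. Moving a frame along this broken path shows, as in [BHMM, §5], that $\rho(\eta)$ is conjugate to
$$\prod_{j=1}^kP(l_j)\exp(v_j),\qquad P(l)=\tau\begin{pmatrix}\cosh\frac l2&\sinh\frac l2\\ \sinh\frac l2&\cosh\frac l2\end{pmatrix},\qquad v_j=x_j\mathbf u+H_jz_j. \tag{3}$$
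Here $H_j$ is the height at the $j$-th crossing. The vector $z_j$ is $z$ or $(-z_d,\dots,-z_1)$, according to the direction of crossing. Neither is parallel to $\mathbf u$. So, with $v^+$ denoting the non-increasing rearrangement of $v$, there is $c_0>0$ such that
$$\varphi(v_j^+)\ge c_0(|x_j|+H_j). \tag{4}$$

Let $\omega_r(v)$ be the sum of the first $r$ coordinates of $v$. Then $\varphi$ is a linear combination of $\omega_1,\dots,\omega_{d-1}$, and $\omega_r(\lambda(M))$ is the logarithm of the spectral radius of $\Lambda^rM$.

In the monomial basis, the generator of $P(l)$ is tridiagonal, with zero diagonal and positive entries next to the diagonal. It therefore acts on $\Lambda^r\mathbb R^d$ by a nonnegative irreducible matrix. This matrix is diagonalizable, its top eigenvalue is $\omega_r(\mathbf u)$, and its eigenvalues differ by integers. By Perron–Frobenius,
$$\Lambda^rP(l)=e^{l\omega_r(\mathbf u)}Q_r(e^{-l}), \tag{5}$$
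where $Q_r$ is a polynomial matrix whose entries are all positive on $[0,1)$. So Lemma 2 applies to the exterior powers of (3), with constants depending only on lower bounds for the $l_j$. Part (a) of that lemma compares $\ell_\rho(\eta)$ with $\sum_j(l_j+\varphi(v_j^+))$.

### Crossings are rare

**Lemma 3.** *There is a constant $C_*$, depending only on $c_0$, with the following property. If $\delta=\delta_{\mathcal D}(X)\ge\frac12$ and $\delta<s\le2$, then for every $k\geq1$,*
$$\sum_{k(\eta)=k}\exp\Big(-\sum_j\big(sl_j+\tfrac{c_0}2|x_j|\big)\Big)\le C_X\Big(\frac{C_*}{(s-\delta)^2}\Big)^k,$$
*where $C_X$ depends only on $X$ and $\mathcal D$.*

*Proof.* Let $Y$ be the disjoint union of the pieces. On $L^2(\hat Y)$, the resolvent $(\Delta-s(1-s))^{-1}$ has norm at most
$$\frac1{(s-\delta)(s+\delta-1)}\le\frac1{(s-\delta)^2}.$$
Its kernel is the sum, over geodesic segments joining two given points, of the Green function of their length $r$:
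$$\frac1{2\pi}\int_r^\infty\frac{e^{-(s-1/2)t}\,dt}{\sqrt{2\cosh t-2\cosh r}}\ \ge\ \frac{e^{-sr}}{4\pi}.$$

Write $o^-,o^+\in\partial Y$ for the ends of an orthogeodesic, and $x+t$ for translation along $\partial Y$. Define an operator $G$ on $L^2(\partial Y)$ by
$$(Gf,f')=\sum_oe^{-sl(o)}\int_0^1f(o^-+t)\,dt\int_0^1f'(o^++t')\,dt'.$$
Given $f,f'\ge0$, extend them, constant along normals, to the collars of width one in the funnels, and by zero elsewhere. This changes $L^2$ norms by a bounded factor. Collar points above $o^-+t$ and $o^++t'$ are joined, through $o$, by a path of length at most $l(o)+4$. The two points and the homotopy class of this path determine $(o,t,t')$. Comparing with the resolvent kernel gives $\|G\|\le C(s-\delta)^{-2}$, with $C$ absolute.

Let $\sigma$ be the gluing involution of $\partial Y$, and put $Vf(x)=\int_{\mathbb R}e^{-c_0|t|/2}f(\sigma x+t)\,dt$. Then $\|V\|\le4/c_0$. Expanding the product gives
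$$(G(VG)^{k-1}1,1)\ge e^{-c_0k/2}\sum\exp\Big(-s\sum_{j\le k}l_j-\frac{c_0}2\sum_{j<k}|x_j|\Big),$$
where the sum is over all compatible sequences $(o_1,x_1,\dots,x_{k-1},o_k)$. The remaining variable $x_k$ ranges over a coset of $\ell_X(\gamma)\mathbb Z$ for some component $\gamma$ of $\mathcal D$. Summing over it costs a factor depending only on $X$ and $\mathcal D$. ∎

**Lemma 4.** *Let $\delta=\delta_{\mathcal D}(X)\ge\frac12$, and let $\rho$ be a grafting of $X$ along $\mathcal D$. Suppose that, for some $\beta>0$,*
$$\ell_\rho(\eta)\ge\sum_j(l_j+c_0|x_j|)+\beta k(\eta)\quad\text{whenever }k(\eta)\ge1.$$
*If $\nu:=4\sqrt{C_*}\,e^{-\beta/4}\le1$, then $\langle k\rangle_\rho\le\nu$.*

*Proof.* Take $s=\delta+\nu/2$. Lemma 3 gives
$$\sum_{k(\eta)\ge1}e^{k(\eta)-s\ell_\rho(\eta)}\le C_X\sum_k(e/4)^k<\infty.$$
If $k(\eta)\ge\nu\ell_\rho(\eta)$, the summand is at least $e^{-(\delta-\nu/2)\ell_\rho(\eta)}$. So $R_T(\rho)$ contains only $O(e^{(\delta-\nu/2)T})$ such classes. Their proportion tends to zero because $h(\rho)\ge\delta$. Since $k/\ell_\rho\le1/\beta$ is bounded, the lemma follows. ∎

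### The cost of adding curves

**Proposition 5.** *Assume $\delta_{\mathcal D}(X)\ge\frac12$.*

*(a) Grafting all components of $\mathcal D$ with height $H\in[0,\infty)$ gives a path of finite length. Denote its limit by $\Phi_{\mathcal D}(X)\in\overline{\mathrm{Hit}}$. In particular, $\Phi_\emptyset(X)=X$.*

*(b) Write $\mathcal D=\mathcal C\sqcup\mathcal E$. Call an orthogeodesic of $\mathcal D$ inner if both its ends lie on $\mathcal E$. Suppose that:*

- *every inner orthogeodesic has length at least $l_0>0$;*
- *any two inner orthogeodesics meeting a component of $\mathcal E$ from opposite sides have total length at least $2w$.*

*Then*
$$d_P(\Phi_{\mathcal C}(X),\Phi_{\mathcal D}(X))\le\varepsilon_{l_0}(w).$$
*The function $\varepsilon_{l_0}$ takes values in $[0,\infty]$, is independent of $X,\mathcal C,\mathcal D$, and tends to $0$ as $w\to\infty$.*

*Proof.* For $0\le H\le L$, let $\rho_{L,H}$ have height $L$ on $\mathcal C$ and height $H$ on $\mathcal E$. Let $k_{\mathcal C}$ count crossings of $\mathcal C$. Below, $C$ and $C_1$ depend only on $l_0$, while $C_X$ may depend on $X$ and $\mathcal D$.

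At most $2k_{\mathcal C}$ of the $o_j$ are not inner. Lemma 2 and (3)–(5) give, for $\ell=\ell_{\rho_{L,H}}$,
$$\ell\ge\sum_j(l_j+c_0|x_j|)+(c_0H-C_1)k+\big(c_0(L-H)-C_X\big)k_{\mathcal C}, \tag{6}$$
$$|\partial_H\ell|+|\partial_H^2\ell|\le Ck+C_Xk_{\mathcal C}.$$
Let $\Lambda_n(L)$ be the length of $H\mapsto\rho_{L,H}$ on $[n,n+1]$, for integers $0\le n<L$. By (2) and Lemma 1,
$$\Lambda_n(L)^2\le3\sup_{n\le H\le n+1}\big(C\langle k\rangle+C_X\langle k_{\mathcal C}\rangle\big). \tag{7}$$

Since $k_{\mathcal C}\le k$, Lemma 4 applies for large $H$ with $\beta=c_0H-C_1-C_X$. So, uniformly in $L$,
$$\Lambda_n(L)\le C_X'e^{-c_0n/8}\qquad\text{for }n\ge n_X. \tag{8}$$
Taking $\mathcal C=\emptyset$, with $l_0$ the length of the shortest orthogeodesic, proves (a).

For (b), note that $\Phi_{\mathcal C}(X)$ is defined, since $\delta_{\mathcal C}\ge\delta_{\mathcal D}$. We may assume $w\ge C_1+1$. All but at most $3k_{\mathcal C}$ of the pairs $(o_j,o_{j+1})$ consist of inner arcs, so $\sum l_j\ge w(k-3k_{\mathcal C})$.

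Fix $n$. For large $L$ and all $H\in[n,n+1]$, (6) gives
$$\ell\ge(w-C_1)k+\tfrac12c_0Lk_{\mathcal C}.$$
Thus $\langle k\rangle\le(w-C_1)^{-1}\le1$ and $\langle k_{\mathcal C}\rangle\le2/(c_0L)$.

For large $L$ the last term of (6) is also nonnegative, and so $\langle k\rangle\le Ce^{-c_0n/4}$. This follows from Lemma 4 with $\beta=c_0H-C_1$ when $n$ exceeds a constant depending only on $l_0$, and from $\langle k\rangle\le1$ otherwise.

By (7) and the domination (8),
$$\limsup_{L\to\infty}\sum_{n<L}\Lambda_n(L)\le C\sum_{n\ge0}\min\big\{(w-C_1)^{-1/2},e^{-c_0n/8}\big\}=:\varepsilon_{l_0}(w).$$
This tends to zero as $w\to\infty$. Finally, $\rho_{L,0}\to\Phi_{\mathcal C}(X)$ and $\rho_{L,L}\to\Phi_{\mathcal D}(X)$. ∎

## 4. Deforming the pieces

Let $X_t$ be an analytic path in $\mathcal T$, with Hölder functions $f_t$ as in §2. For a piece $Y$, let $K_Y\subset T^1S$ be the set of geodesics that stay in $Y$. It is a basic set, and the facts of §2 hold on it with $\delta(Y)$ in place of $h$. Let $m_{Y,t}$ be the corresponding measure, and put
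$$A_Y(t)=\int\dot f_t\,dm_{Y,t},\qquad B_Y(t)=\int\ddot f_t\,dm_{Y,t}.$$
By (2), these depend only on the path of hyperbolic structures on $Y$.

**Proposition 6.** *Let $0\le t_1-t_0\le1$, and assume $\delta_{\mathcal D}(X_t)\ge\frac12$ on $[t_0,t_1]$. Suppose that $|A_Y(t)|,|B_Y(t)|\le\kappa$ whenever $Y$ is dominant at time $t$. Then*
$$d_P(\Phi_{\mathcal D}(X_{t_0}),\Phi_{\mathcal D}(X_{t_1}))^2\le3\kappa(t_1-t_0).$$

*Proof.* Constants in this proof may depend on the path. Let $\rho^H_t$ be the grafting of $X_t$ along $\mathcal D$ with height $H$.

*Step 1: the first two $t$-derivatives of $e^{-l_j}$ are $O(1)$, and those of $x_j$ are $O(1+|x_j|)$.*

Normalize a lift of a component $\gamma$ of $\mathcal D$ to have endpoints $0,\infty$. Let $\psi_t$ be the boundary conjugacy from $X_{t_0}$ to $X_t$ fixing $0,1,\infty$. By Ahlfors–Bers, $\psi_t$ extends to a holomorphic motion for complex $t$ near $[t_0,t_1]$. So the $t$-derivatives of $\log|\psi_t(y)|$ are bounded for $y$ in compact subsets of $\mathbb R\setminus\{0\}$.

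Consider a neighbouring lift, with endpoints $y,y'$ of the same sign and $|y|<|y'|$. The common perpendicular has its foot at height $\sqrt{yy'}$, and its length satisfies $e^{-l}=\tanh(\frac14\log(y'/y))$. This lift is disjoint from its $\gamma$-translate, so $y'/y\le e^{\ell(\gamma)}$. A power of $\gamma$ therefore moves both endpoints into a fixed compact subset of $\mathbb R\setminus\{0\}$.

This proves the bound for $e^{-l_j}$. It also shows that $x_j$ is a fixed integer multiple of $\ell_{X_t}(\gamma)$ plus a function of bounded $C^2$ norm, which proves the bound for $x_j$.

*Step 2: for $i=0,1,2$,*
$$|\partial_t^i(\ell_{\rho_t^H}-\ell_{X_t})(\eta)|\le C(1+H)^2k(\eta). \tag{9}$$

The difference vanishes if $k(\eta)=0$. Otherwise, apply Lemma 2 with
$$P_j=Q_r(e^{-l_j}),\qquad D_j=(\cosh x_j)^{-\omega_r(\mathbf u)}\Lambda^r\exp(v_j).$$
Let $J_0$ be $\{1,\dots,r\}$ if $x_j\ge0$, and $\{d-r+1,\dots,d\}$ otherwise. By Step 1, the first two derivatives of $\log D_j(J_0)$ are $O((1+|x_j|)^2e^{-2|x_j|})=O(1)$. For $J\ne J_0$, those of $\log D_j(J)$ are $O(1+|x_j|)$, while $\pi_j(J)\le\min\{1,e^{CH-|x_j|}\}$.

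So the hypothesis of Lemma 2(b) holds with constant $C(1+H)^2$. Also $\log\max D_j=O(1+H)$. Hence $\ell_{\rho^H_t}(\eta)-\sum_j(l_j+\log\cosh x_j)$ has $C^2$ norm at most $C(1+H)^2k$. Subtracting the case $H=0$ gives (9).

*Step 3: passage to the limit.*

Let $m_t^H,A^H,B^H$ be the objects of §2 for the path $\rho_t^H$. By (6) with $\mathcal C=\emptyset$ and Lemma 4, $\langle k\rangle\le Ce^{-c_0H/4}$ for large $H$, uniformly in $t$. By (2) and (9), uniformly in $t$ as $H\to\infty$,
$$\int f_t\,dm_t^H=1+o(1),\qquad A^H(t)=\int\dot f_t\,dm^H_t+o(1),\qquad B^H(t)=\int\ddot f_t\,dm^H_t+o(1).$$
In particular, $A^H$, $B^H$ and the masses of $m_t^H$ are uniformly bounded.

Fix $t$ and let $m$ be a weak limit of $m_t^H$. Then $\int f_t\,dm=1$. Also $\operatorname{ent}(m)\ge\delta_{\mathcal D}(X_t)$, by upper semicontinuity.

The vectors whose geodesic crosses $\mathcal D$ transversally at a time in $(0,1)$ form an open set. By (2), its $m_t^H$-measure is at most $\langle k\rangle$, so its $m$-measure is zero. Thus $m$ is carried by $\bigcup_YK_Y$. The variational principle on each $K_Y$ now forces $m$ to be a convex combination of the $m_{Y,t}$ with $Y$ dominant.

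It follows that $\limsup_H|A^H(t)|\le\kappa$ and $\limsup_H|B^H(t)|\le\kappa$. Lemma 1 and Fatou's lemma finish the proof. ∎

**Corollary 7.** *Assume $\delta_{\mathcal D}\ge\frac12$ along an analytic path $X_t$.*

*(a) The point $\Phi_{\mathcal D}(X_t)$ depends continuously on $t$.*

*(b) It is constant if the pieces whose hyperbolic structure varies are never dominant.*

*In particular, $\Phi_{\mathcal D}(X)$ is unchanged by twisting $X$ along $\mathcal D$, and it is fixed by the Dehn twist about each component of $\mathcal D$.*

*Proof.* The quantities $A_Y,B_Y$ are locally bounded in $t$, and they vanish if the structure on $Y$ is constant. This gives (a) and (b). A Dehn twist $T$ about a component of $\mathcal D$ preserves the oriented multicurve, so $T\Phi_{\mathcal D}(X)=\Phi_{\mathcal D}(TX)=\Phi_{\mathcal D}(X)$. ∎

## 5. Genus at least three

**Proposition 8.** *If $\mathcal D$ has at least three pieces, then $\iota$ is constant on the stratum of $\overline{\mathcal T}$ where $\mathcal D$ is pinched.*

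*Proof.* The stratum is a product of Teichmüller spaces. So it suffices to treat two points $Z_0,Z_1$ that differ on only one piece $Y$. Choose a boundary curve $\gamma$ of $Y$. It borders at most two pieces, so some piece $Y'$ is not adjacent to $\gamma$.

Extend $\mathcal D$ to a pants decomposition. For $0<\epsilon'\le\epsilon$, define $X_t$, $0\le t\le1$, in Fenchel–Nielsen coordinates as follows:

- $\gamma$ has length $\epsilon$, and the other curves of $\mathcal D$ have length $\epsilon'$;
- the twists along $\mathcal D$ are zero;
- the remaining coordinates interpolate linearly between those of $Z_0$ and $Z_1$.

Only the piece $Y$ varies. By the collar lemma, if $\epsilon$ is small then every interior simple closed geodesic of $Y$ has length at least $\epsilon$, for all $t$ and $\epsilon'$.

We bound $\lambda_0(\hat Y)$ from below. Let $\Omega\subset\hat Y$ be a compact connected smooth domain. Fill in its complementary discs, which only decreases the ratio of its perimeter $L$ to its area $a$. Then $\chi(\Omega)\ge\chi(Y)$. The isoperimetric inequality in curvature $-1$ reads $L^2\ge a^2+4\pi\chi(\Omega)a$ [BZ, §2.2].

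If $\chi(\Omega)\ge0$, this gives $a\le L$. Otherwise it gives $a\le L+4\pi|\chi(Y)|$. In that case some boundary curve of $\Omega$ is homotopic to $\gamma$ or to an interior geodesic, so $L\ge\epsilon$. Cheeger's inequality yields
$$\lambda_0(\hat Y)\ge\tfrac14\big(1+4\pi|\chi(Y)|/\epsilon\big)^{-2},$$
independently of $t$ and $\epsilon'$.

On $\hat Y'$, take the test function that equals $1$ on $Y'$ and decreases linearly to $0$ across the unit collars in the funnels. It shows that $\lambda_0(\hat Y')=O(\epsilon')$. So for $\epsilon'$ small in terms of $\epsilon$, we have $\delta(Y')>\max\{\frac12,\delta(Y)\}$ for all $t$. Corollary 7 gives
$$\Phi_{\mathcal D}(X_0)=\Phi_{\mathcal D}(X_1).$$

By the collar lemma, every orthogeodesic has length at least $w(\epsilon)$, where $w(\epsilon)\to\infty$ as $\epsilon\to0$. Proposition 5(b) with $\mathcal C=\emptyset$ gives
$$d_P(X_0,X_1)\le2\varepsilon_1(w(\epsilon))\longrightarrow0.$$
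Since $X_0\to Z_0$ and $X_1\to Z_1$ in $\overline{\mathcal T}$, we conclude that $\iota(Z_0)=\iota(Z_1)$. ∎

**Proof of parts 1 and 3 for $g\ge3$.** Two pants decompositions related by an elementary move share a multicurve with at least $2g-3\ge3$ pieces. Their maximally noded surfaces lie in the closure of its stratum, so they have the same image under $\iota$.

The pants graph is connected [HT]. Hence all maximally noded surfaces have the same image $p$, and $p$ is fixed by $\mathrm{Mod}(S)$. The closure of every stratum contains a maximally noded surface, so Proposition 8 also gives part 3. ∎

**Proof of part 4.** Wolpert proved that a multicurve of total length $L$ on a finite-area hyperbolic surface can be pinched along a path of Weil–Petersson length at most $\sqrt{2\pi L}$ [W2, §4]. The strata carry the product Weil–Petersson metrics [Ma], so this estimate can be iterated, as in [CP].

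Given $X\in\mathcal T$, first pinch a systole, which has length $O(\log g)$. If the result has at most two parts, then one part $W$ has $\chi(W)\le-2$. Expand a cusp neighbourhood in $W$, starting from the horocycle of length one, until it touches itself. Its area is at most $4\pi(g-1)$. We obtain an essential simple arc of length at most $2\log(4\pi g)$ from that horocycle to itself.

A neighbourhood of the cusp and this arc is a pair of pants. Its other two boundary curves have representatives of length at most $1+2\log(4\pi g)$. Pinch those that are not peripheral. This splits off a thrice-punctured sphere, and it increases the number of parts because $\chi(W)\le-2$.

After at most two such steps there are at least three parts. The total Weil–Petersson length is $O(\sqrt{\log g})$, with an absolute constant. By (1) and part 3, $d_P(X,p)\le C\sqrt{(\log g)/g}$. ∎

## 6. Genus two

Let $a,a',\mu,b',b$ be the standard chain of five curves. Their Dehn twists generate $\mathrm{Mod}(S)$. Let $c$ be the curve separating $a\cup a'$ from $b\cup b'$; it meets $\mu$ twice. We use the pants decompositions
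$$\mathcal P=\{a,b,c\},\qquad\mathcal P'=\{a,b',c\},\qquad\mathcal Q=\{a,b,\mu\}.$$
If $a,b,c$ have lengths $x,y,K$ in $X$, write $\Psi(x,y,K)=\Phi_{\mathcal P}(X)$ whenever this is defined. By Corollary 7, it does not depend on the twist coordinates.

We need three facts about pairs of pants.

**(P1)** *If one boundary length tends to $0$ and the others converge in $[0,\infty)$, then $\liminf\delta>\frac12$.*

The limit group is non-elementary and contains a parabolic, so its exponent exceeds $\frac12$ [Be]. The exponent is lower semicontinuous under algebraic convergence [BJ, Theorem 2.4].

**(P2)** *The exponent $\delta$ is strictly decreasing in each boundary length.*

One boundary length can be increased by any amount by inserting a Thurston strip along the simple arc from that boundary to itself [PT]. Collapsing the strip is $1$-Lipschitz, and it shortens each crossing of the strip by a definite amount. Let primes refer to the larger surface. Its measure $m'$ has full support in $K_Y$, so (2) gives $\int f\,dm'<1$. Hence $\delta'=\operatorname{ent}(m')\le\delta\int f\,dm'<\delta$.

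**(P3)** *The simple orthogeodesic from a boundary curve to itself is the shortest orthogeodesic from that curve to itself.*

Every such arc crosses the seam joining the other two boundary curves, and the simple one consists of two shortest paths to that seam.

In the pants with lengths $(y,y,K)$, let $2r(y,K)$ be the length of the simple orthogeodesic from the third boundary to itself. Its feet are antipodal, by symmetry. Let $y'$ be the length of the seam joining the first two boundaries. The right-angled pentagon formula gives
$$\sinh r(y,K)\,\sinh\tfrac K4=\cosh\tfrac y2,\qquad \sinh\tfrac y2\,\sinh\tfrac{y'}2=\cosh\tfrac K4. \tag{10}$$

By (P1), (P2) and Corollary 7, if $x$ is small in terms of $K$ and $y\ge x$, then
$$\Psi(x,y,K)=\Psi(x,x,K)=\Psi(y,x,K). \tag{11}$$

**Lemma 9.** *For $K\ge10$, the limit $p_K=\lim_{x\to0}\Psi(x,x,K)$ exists.*

*Proof.* Constants here may depend on $K$. Put $\epsilon=e^{-t}$, and consider the path with lengths $(2\epsilon,1,K)$ for large $t$. The only dominant piece is the pair of pants $Y$ with lengths $(2\epsilon,2\epsilon,K)$. By (P1), there is a fixed $\delta_0\in(\frac12,1)$ with $\delta=\delta(Y)\ge\delta_0$. We will show that
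$$|A_Y(t)|,\ |B_Y(t)|\le C\epsilon^{2\delta_0-1}. \tag{12}$$
Proposition 6 on unit intervals, together with (11), then proves the lemma.

For $n\neq0$ put $\sigma_n=\sinh(n\epsilon)/\epsilon$ and $q_n=\epsilon\coth(n\epsilon)$. Then $|\sigma_n|\ge1$ and $|q_n|\le2$. Let $M>0$ solve $\sigma_1(M-\epsilon^2/M)=2\cosh(K/4)$. Near $\epsilon=0$, the function $M$ is analytic and at least $10$. Set
$$U=\exp\begin{pmatrix}0&M\\ \epsilon^2/M&0\end{pmatrix},\qquad W=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
The matrices $U$ and $WUW^{-1}$ have trace $2\cosh\epsilon$, and their product has trace $-2\cosh(K/2)$. So they freely generate the holonomy group of $Y$.

Apart from powers of the generators, each conjugacy class is represented by $\pm WU^{n_1}\cdots WU^{n_k}$, with $k$ even and all $n_j\ne0$. We have
$$WU^n=M\sigma_nN_n,\qquad N_n=\begin{pmatrix}-\epsilon^2/M^2&-q_n/M\\ q_n/M&1\end{pmatrix}.$$
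After conjugation by a fixed rotation through $\pi/4$, all entries of all $N_n$ lie in $[\frac14,1]$. The word $\mathbf n=(n_1,\dots,n_k)$ has translation length
$$\ell(\mathbf n)=2\sum_j\log|M\sigma_{n_j}|+2\log\big(\text{spectral radius of }N_{n_1}\cdots N_{n_k}\big).$$
This formula has three consequences.

- $\ell(\mathbf n)\ge k$.
- Replacing a letter $n_j$ by $1$ decreases $\ell$ by $2\log|\sigma_{n_j}|+O(1)$.
- $|\partial_t^i\ell(\mathbf n)|\le C\epsilon\sum_j|n_j|$ for $i=1,2$.

For the last one, note that $(u\partial_u)^i$ applied to $u\coth u$ or to $\log(\sinh u/u)$ gives $O(|u|)$. Hence $\partial_t^iN_n=O(\epsilon)$ and $\partial_t^i\log|M\sigma_n|=O(\epsilon|n|)$, and Lemma 2 applies.

For Hölder $F$, the integral $\int F\,dm_{Y,t}$ is the limit, as $s\downarrow\delta$, of
$$\sum_\eta\Big(\int_\eta F\Big)e^{-s\ell(\eta)}\Big/\sum_\eta\ell(\eta)e^{-s\ell(\eta)}.$$
The sums are over primitive closed geodesics of $Y$, and the denominator diverges [PP]. We may sum instead over all words $\mathbf n$ with weight $2/k$, since proper powers and the generators contribute bounded amounts.

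For fixed $k$ and $j$, replacing the $j$-th letter by $1$ gives
$$\sum_{\mathbf n}|n_j|e^{-s\ell(\mathbf n)}\le C\Big(\sum_{n\ne0}|n||\sigma_n|^{-2\delta_0}\Big)\sum_{\mathbf n}e^{-s\ell(\mathbf n)}.$$
Sum over $j$ and $k$, and use $k\le\ell(\mathbf n)$. We obtain
$$|A_Y|,\ |B_Y|\le C\epsilon\sum_{n\ne0}|n||\sigma_n|^{-2\delta_0}\le2C\epsilon^{2\delta_0-1}\int_0^\infty\frac{u\,du}{(\sinh u)^{2\delta_0}}.$$
The last step uses that the integrand is decreasing. The integral is finite because $\delta_0<1$. This proves (12). ∎

**Lemma 10.** *For $10\le K\le K'$, both $d_P(p_K,p_{K'})$ and $d_P(p_K,T_\mu p_K)$ are at most $2\varepsilon_1(K/2)$.*

*Proof.* Take $y$ large, and then $x$ small. Let $X$ have $\mathcal P$-lengths $(x,y,K)$. The simple orthogeodesics from $c$ to itself on its two sides both have antipodal feet. Curves in $S\setminus(a\cup b)$ meeting $c$ twice differ by half twists about $c$. So we can choose the twist along $c$ so that these two arcs join up to form $\mu$.

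The two halves of $c$ are then the simple orthogeodesics from $\mu$ to itself in the two pieces of $\mathcal Q$. By (P3), every orthogeodesic of $\mathcal Q$ from $\mu$ to $\mu$ has length at least $K/2$.

Twist $X$ along $\mu$ until $c$ has length $K'$, and call the result $X'$. This is possible because the length of $c$ tends to infinity under twisting. The surfaces $X$ and $X'$ have the same $\mathcal Q$-pieces. The length $2r(x,K)+2r(y,K)$ of $\mu$ converges as $x\to0$. So by (P1), $\delta_{\mathcal P}$ and $\delta_{\mathcal Q}$ exceed $\frac12$ at both $X$ and $X'$ when $x$ is small.

By Corollary 7, $q:=\Phi_{\mathcal Q}(X)=\Phi_{\mathcal Q}(X')$, and $q$ is fixed by $T_\mu$.

For $Z\in\{X,X'\}$, apply Proposition 5(b) twice with $\mathcal C=\{a,b\}$. Taking $\mathcal E=\{\mu\}$ gives
$$d_P(\Phi_{\mathcal C}(Z),q)\le\varepsilon_1(K/2).$$
Now take $\mathcal E=\{c\}$. By (P3) and (10), all inner arcs have length at least $l_0=2r(0,K')$, and those on the side of $b$ have length at least $2r(y,K')$. Hence
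$$d_P(\Phi_{\mathcal C}(Z),\Phi_{\mathcal P}(Z))\le\varepsilon_{l_0}(r(y,K')).$$

So $\Psi(x,y,K)$, $T_\mu\Psi(x,y,K)$ and $\Psi(x,y,K')$ all lie within $\varepsilon_1(K/2)+\varepsilon_{l_0}(r(y,K'))$ of $q$. Let $x\to0$, using (11). Then let $y\to\infty$, so that $r(y,K')\to\infty$ while $l_0$ stays fixed. ∎

**Proof of part 1 for $g=2$.** By Lemma 10, $p=\lim_{K\to\infty}p_K$ exists and is fixed by $T_\mu$. It is fixed by $T_a$ and $T_b$ by Corollary 7.

For $T_{b'}$, choose $y=y(K)$ with $\sinh^2(y/2)=\cosh(K/4)$. Then $y\to\infty$ as $K\to\infty$. Let $X$ have $\mathcal P$-lengths $(x,y,K)$ with $x$ small. Choose the twist along $b$ so that the seam between the two copies of $b$ closes up to $b'$. By (10), the curves $b$ and $b'$ both have length $y$, and they are perpendicular.

An orthogeodesic of $\mathcal P$ with both ends on $b$ must cross the simple arc from $c$ to $c$. That arc lies at distance $y/2$ from each copy of $b$, so the orthogeodesic has length at least $y$. The same holds for $b'$ and $\mathcal P'$.

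Proposition 5(b), applied twice with $\mathcal C=\{a,c\}$, gives
$$d_P(\Phi_{\mathcal P}(X),\Phi_{\mathcal P'}(X))\le2\varepsilon_1(y).$$
The point $\Phi_{\mathcal P'}(X)$ is fixed by $T_{b'}$. Letting $x\to0$ gives $d_P(p_K,T_{b'}p_K)\le4\varepsilon_1(y(K))$, which tends to $0$ as $K\to\infty$. So $T_{b'}p=p$.

By (11), the same argument with the two sides of $c$ exchanged gives $T_{a'}p=p$. All five generators fix $p$, and the theorem is proved. ∎

## References

[ACR] T. Aougab, M. Clay, Y. Rieck, *Thermodynamic metrics on outer space*, arXiv:2009.13314.

[BCLS] M. Bridgeman, R. Canary, F. Labourie, A. Sambarino, *The pressure metric for Anosov representations*, Geom. Funct. Anal. 25 (2015).

[Be] A. Beardon, *The exponent of convergence of Poincaré series*, Proc. London Math. Soc. 18 (1968).

[BHMM] P.-L. Blayac, U. Hamenstädt, T. Marty, A. E. Monti, *Hitchin grafting representations II: Dynamics*, arXiv:2407.07748.

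[BJ] C. Bishop, P. Jones, *Hausdorff dimension and Kleinian groups*, Acta Math. 179 (1997).

[BZ] Yu. Burago, V. Zalgaller, *Geometric Inequalities*, Springer, 1988.

[CP] W. Cavendish, H. Parlier, *Growth of the Weil–Petersson diameter of moduli space*, arXiv:1004.3029.

[FHJZ] E. Fioravanti, U. Hamenstädt, F. Jäckel, Y. Zhang, preprint on the pressure metric on quasi-Fuchsian space (2024), as cited in [BHMM].

[HT] A. Hatcher, W. Thurston, *A presentation for the mapping class group of a closed orientable surface*, Topology 19 (1980).

[Ma] H. Masur, *Extension of the Weil–Petersson metric to the boundary of Teichmüller space*, Duke Math. J. 43 (1976).

[Mc] C. McMullen, *Thermodynamics, dimension and the Weil–Petersson metric*, Invent. Math. 173 (2008).

[PP] W. Parry, M. Pollicott, *Zeta functions and the periodic orbit structure of hyperbolic dynamics*, Astérisque 187–188 (1990).

[PT] A. Papadopoulos, G. Théret, *Shortening all the simple closed geodesics on surfaces with boundary*, Proc. Amer. Math. Soc. 138 (2010).

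[Su] D. Sullivan, *Related aspects of positivity in Riemannian geometry*, J. Differential Geom. 25 (1987).

[W1] S. Wolpert, *Thurston's Riemannian metric for Teichmüller space*, J. Differential Geom. 23 (1986).

[W2] S. Wolpert, *Behavior of geodesic-length functions on Teichmüller space*, J. Differential Geom. 79 (2008).
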